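\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\wt{\widetilde}
\newcommand{\av}[1]{[\![#1]\!]}
\title{Radiative transfer from QED: the kinetic limit of a gas of spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the nonlinear equations of radiative transfer of Einstein and Milne, with absorption, stimulated emission and spontaneous emission, from a Hamiltonian of quantum electrodynamics (QED). A number of order $h^{-2}$ of spins $1/2$, fixed at random points, interact with a quantized field during a time of order $h^{-1}$. The initial state may be far from equilibrium. There is no added noise, and no rotating wave or Markov approximation. We let $h\to0$, and then let the spread of the Larmor frequencies become large compared with the natural line width. The result holds on a short kinetic time interval for a cloud of any optical thickness, and for all kinetic times when the thickness is below a fixed constant. The proof compares the Heisenberg equations with equations posed in the commutant of the algebra of observables.
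\end{abstract}

\tableofcontents
\parindent=0pt
\parskip 7pt

\section{Introduction.}\label{s1}

Since Einstein \cite{Ein} and Milne \cite{Mil}, light in a gas of two-level atoms has been described by a transport equation for the photons, coupled to a rate equation for the atoms. The goal of this article is to deduce this nonlinear system from the quantum dynamics.

Our starting point is the model of $N$ fixed spins in the quantized field studied by Amour, Lascar and Nourrigat \cite{ALN}. They prove that the evolved observables are Weyl operators on a Wiener space. Their bounds involve a quadratic form whose trace is of order $N^2t^2$. The Bloch equations and the relaxation of the spins are obtained in \cite{AJN} and \cite{AN}; see also Davies \cite{Dav}. In these works $N$ is fixed, and the photon distribution is unchanged at leading order. Radiative transfer requires $t\sim h^{-1}$ and $N\sim h^{-2}$, with the spins spread over a region of size $h^{-1}$. The lifetime of a spin, the mean free path of a photon and the size of the cloud are then comparable. We take this common length as the unit of space and time.

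We define first the model. Fix $\beta>0$ and a function $g\geq0$ such that $G=g^2$ is in $C_c^\infty(\R^3\setminus\{0\})$ and is not identically zero on the sphere $S^2$. With the usual creation and annihilation operators, set
\begin{equation}\label{A}
A(x)=h\int g(h\xi)\big(e^{ix\cdot\xi}a(\xi)+e^{-ix\cdot\xi}a^*(\xi)\big)d\xi ,
\end{equation}
\begin{equation}\label{H}
H=\int|\xi|a^*(\xi)a(\xi)d\xi+\sum_j\Big(\frac{\omega_j}2\sigma_j^3+\sigma^1_jA(x_j)\Big),\qquad \omega_j=\frac1h+W\nu_j .
\end{equation}
The parameter $W\geq1$ measures the inhomogeneous broadening. After the change of units, this is the Hamiltonian of \cite[Section 7]{ALN} in which only the transverse coupling $\sigma_1B_1$ is kept, the cutoff $\chi_0$ vanishes near $0$ and near infinity, and the external field varies slightly from spin to spin. In that case $G(k)$ is a multiple of $\chi_0(|k|)^2|k|(1-k_1^2/|k|^2)$. It is also the usual model of two-level atoms with parallel dipoles, and we call the spins atoms.

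\begin{defi}\label{d1}
Let $\rho\geq0$ be in $C_c^\infty(\R^3\times\R)$, and let $p_0:\R^3\times\R\to(0,1)$ be smooth. The points $(x_j,\nu_j)$ form a Poisson process of intensity
$$(2\pi)^{-3}h^{-2}W\rho(x,\nu)\,dx\,d\nu .$$
The initial state is a product state. Atom $j$ has the density matrix ${\rm diag}(p_0,1-p_0)$, with $p_0$ taken at $(x_j,\nu_j)$. The field is in the thermal state of density $n_0(h\xi)$, where $n_0(k)=(e^{\beta|k|}-1)^{-1}$. We denote by $\Omega$ a vector representing this state (Section \ref{s2}), and by $\E$ the expectation over the points.
\end{defi}

No relation between $p_0$ and $\beta$ is assumed. In particular the populations may be inverted. Set
$$b(\theta)=2\pi G(\theta),\qquad \gamma=\int_{S^2}b(\theta)d\theta,\qquad n^0=(e^\beta-1)^{-1}.$$
The Einstein--Milne system, for the excited fraction $p(t,x,\nu)$ and the photon occupation number $n(t,x,\theta,\nu)$, is
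\begin{equation}\label{EM}
\begin{split}
(\partial_t+\theta\cdot\nabla_x)n&=b(\theta)\rho(x,\nu)\big[p(1+n)-(1-p)n\big],\\
\partial_tp&=-\int_{S^2}b(\theta)\big[p(1+n)-(1-p)n\big]d\theta ,
\end{split}
\end{equation}
with $p=p_0$ and $n=n^0$ at $t=0$. Integration along the rays and Picard iteration give a unique global continuous solution with $0\leq p\leq1$ and $n\geq0$.

We consider two observables. For a real $\psi\in C_c^\infty(\R^4)$, the empirical population is
$$P_h(t)=(2\pi)^3h^2W^{-1}\sum_j\psi(x_j,\nu_j)\frac{1+\sigma_j^3(t)}2 .$$
For a real $\varphi\in C^\infty(\R^3)$, let $A^\varphi$ be the field (\ref{A}) with $g$ replaced by $\varphi g$, and let $B^\varphi(x,s)$ be its Heisenberg evolution. For $\chi\in C_c^\infty((0,1))$ and $t\geq1/W$, the intensity seen at $x$ through a filter in direction and frequency is, as in \cite{EW},
$$I_h(t,x)=\Vert D(t,x)\Omega\Vert^2,\qquad D(t,x)=W^{1/2}\int\chi(W(t-s))e^{is/h}B^\varphi(x,s)ds .$$
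Finally, let $d_\rho$ be the diameter of the support of $\rho$ in the variable $x$, and set
\begin{equation}\label{a0}
\alpha_0(v)=\sum_f\sup_x\Big|\int\rho(x,\nu)f(x,\nu)e^{i\nu v}d\nu\Big|,\qquad\Vert\rho\Vert_*=\int_\R\alpha_0(v)dv,
\end{equation}
where $f$ runs over $1$, $p_0$, $1/p_0$ and $1/(1-p_0)$. The number $\Vert\rho\Vert_*$ is finite.

\begin{theo}\label{main}
There is $c_0>0$, depending only on $g$ and $\beta$, such that the following holds whenever
\begin{equation}\label{small}
\min(T,d_\rho)\,\Vert\rho\Vert_*\leq c_0 .
\end{equation}
i) For each $W\geq1$ there are nonrandom functions $p_W$ and $I_W$ such that, for $t\leq T$ and every compact set $X\subset\R^3$,
$$\lim_{h\to0}\E\Big\Vert\Big(P_h(t)-\int\psi\rho\,p_W(t)\,dx\,d\nu\Big)\Omega\Big\Vert^2=0,$$
$$\lim_{h\to0}\E\int_X|I_h(t,x)-I_W(t,x)|dx=0\qquad(t\geq1/W).$$
ii) Let $(p,n)$ be the solution of (\ref{EM}). When $W\to\infty$, $p_W$ tends to $p$ uniformly on $[0,T]\times\{\rho>0\}$. For $0<t\leq T$ and uniformly in $x$,
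$$I_W(t,x)\to\int_{S^2\times\R}G(\theta)\varphi(\theta)^2|\widehat\chi(\nu)|^2n(t,x,\theta,\nu)d\theta\,d\nu,\qquad\widehat\chi(\nu)=\int\chi(v)e^{i\nu v}dv .$$
\end{theo}

Thus every cloud obeys (\ref{EM}) on a time interval of positive length. If $d_\rho\Vert\rho\Vert_*\leq c_0$, the cloud obeys (\ref{EM}) for all times. Since $c_0$ does not depend on $h$ or $W$, all orders of multiple scattering contribute to the limit, and the saturation of the atoms is not linearized. The two cases correspond to the theorems of Lanford \cite{Lan} and of Illner and Pulvirenti \cite{IP} for hard spheres. We do not treat long times in thick clouds, zero temperature, or pure initial states of the atoms.

To our knowledge, no derivation of (\ref{EM}) from a quantum Hamiltonian was available. Hepp and Lieb \cite{HL} derive nonlinear laser equations in a mean field model, with finitely many modes and with reservoirs. The kinetic limits of \cite{EY} and \cite{EE} concern one particle and give linear equations. Kraisler and Schotland \cite{KS} obtain linear transfer equations for a single photon by formal asymptotics. The closest work in physics is that of Binninger, Shatokhin, Buchleitner and Wellens \cite{BSBW}. Starting from a master equation, they select and sum ladder diagrams for intense light in a dilute cloud. Nonlinear kinetic equations for classical waves are derived by Deng and Hani \cite{DH}. For quantum gases, Madsen, Nam, Spohn and Tran \cite{MNST}, following \cite{LS}, recently obtained the equilibrium time correlations at short kinetic times. They describe the nonlinear problem out of equilibrium as a long standing one.

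The main difficulty is stability. To compare two solutions of the Heisenberg equations in the norm $\Vert X\Omega\Vert$, one has to multiply their difference on the right by a field operator, and this operation is not continuous. We construct instead the approximate solution in the commutant (Section \ref{s2}). It is not selfadjoint, but it commutes with the true solution. The difference then satisfies a linear equation, in which the true solution enters only through Pauli matrices. A bound for the random matrix of the retarded interaction (Section \ref{s3}) and moment bounds for the approximate solution (Section \ref{s4}) give the comparison (Section \ref{s5}). In this way only diagrams of bounded order have to be estimated as $h\to0$. The limit is computed in Section \ref{s6}.

Several tools are borrowed. The commutant is that of Araki and Woods \cite{AW}, used for the spin-boson model in \cite{JP}. The role of cactus graphs is familiar from traffic probability \cite{AM}, \cite{GJKP}. The power counting uses Hepp sectors \cite{Hep}. The end of the stability argument follows the uniqueness proof of Yudovich \cite{Yud}.

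Until Section \ref{s6.2}, $W$ and $T$ are fixed, and constants may depend on them unless the contrary is stated. We write $\langle v\rangle=(1+v^2)^{1/2}$ and $\delta_h(t)=h^{-1}\langle t/h\rangle^{-3}$.

\section{The Heisenberg equations and their mirror image.}\label{s2}

\subsection{The representation.}

The Hilbert space is the tensor product of the symmetric Fock space over $L^2(\R^3)\oplus L^2(\R^3)$, with annihilation operators $a_1,a_2$, and of one factor $\C^2\otimes\C^2$ for each atom. The Pauli matrices act on the first copy of $\C^2$. With $n_0=n_0(h\xi)$, set
$$a=\sqrt{1+n_0}\,a_1+\sqrt{n_0}\,a_2^*,\qquad\wt a=\sqrt{1+n_0}\,a_2+\sqrt{n_0}\,a_1^* .$$
The vector $\Omega$ is the product of the vacuum and of the vectors $\sqrt{p_0}\,|{\uparrow\uparrow}\rangle+\sqrt{1-p_0}\,|{\downarrow\downarrow}\rangle$. Let $A(x,t)$ be the free field, obtained from (\ref{A}) by replacing $x\cdot\xi$ by $x\cdot\xi-t|\xi|$. We define the mirror operators
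$$\wt A(x,t)=h\int g(h\xi)\Big(e^{-\beta h|\xi|/2}e^{i(x\cdot\xi-t|\xi|)}\wt a^*(\xi)+e^{\beta h|\xi|/2}e^{-i(x\cdot\xi-t|\xi|)}\wt a(\xi)\Big)d\xi,$$
$$\wt S_j=\Big(\sqrt{\tfrac{p_0}{1-p_0}}\,1\otimes\sigma^+,\ \sqrt{\tfrac{1-p_0}{p_0}}\,1\otimes\sigma^-,\ 1\otimes\sigma^3,\ 1\Big).$$
These operators and their adjoints commute with all the $A(y,s)$ and $\sigma_i$. Moreover
$$\wt A(x,t)\Omega=A(x,t)\Omega,\qquad\wt S_j\Omega=(\sigma_j^-,\sigma^+_j,\sigma^3_j,1)\Omega .$$
If $X$ and $Y$ are each $\wt A$ or $\wt A^*$, a direct computation gives
\begin{equation}\label{contr}
\langle\Omega,X(x,t)Y(y,s)\Omega\rangle=\sum_{\eta=\pm}h^2\int(Gn_\eta)(h\xi)e^{i\eta((x-y)\cdot\xi-(t-s)|\xi|)}d\xi .
\end{equation}
Here $n_\pm$ are smooth, positive and radial, and $n_+n_-=n_0(1+n_0)$. If $X=Y=\wt A$, then $n_+=n_0$ and $n_-=1+n_0$.

We work on the space ${\cal D}$ of vectors lying in the domain of every exponential of the number operator. A Dyson series whose generator is affine in the fields, with bounded coefficients, converges on ${\cal D}$ and preserves it. This defines the unitary propagator $U(t)$ of the interaction picture, with generator
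$$\sum_j(e^{i\omega_jt}\sigma_j^++e^{-i\omega_jt}\sigma_j^-)A(x_j,t).$$
It commutes with the mirror operators.

\subsection{The two equations.}

Let $S_j(t)=U(t)^*(\sigma_j^-,\sigma_j^+,\sigma_j^3,1)U(t)$, with components $S^-,S^+,S^3,S^0$. Set
$$e_j(t)=(e^{-i\omega_jt},e^{i\omega_jt},0,0),\qquad M_j(t)=e^{i\omega_jt}M_++e^{-i\omega_jt}M_-,$$
$$M_+S=(iS^3,0,-2iS^+,0),\qquad M_-S=(0,-iS^3,2iS^-,0).$$
Differentiation gives the Heisenberg equations
\begin{equation}\label{heis}
\begin{split}
S_j'(t)&=M_j(t)S_j(t)B(x_j,t),\\
B(x,t)&=A(x,t)+\sum_i\int_0^tK(x-x_i,t-s)\,e_i(s)\cdot S_i(s)ds,
\end{split}
\end{equation}
where $B(x,t)=U(t)^*A(x,t)U(t)$ and
\begin{equation}\label{K}
K(x,t)=\sum_{\eta=\pm}(-i\eta)h^2\int G(h\xi)e^{i\eta(x\cdot\xi-t|\xi|)}d\xi .
\end{equation}
The second equation also holds for $B^\varphi$, with $A^\varphi$ and with $\varphi G$ in (\ref{K}). For a family $u_i(t)$ of vectors or operators with four components, set
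$$(Ku)_j(t)=\sum_{i\neq j}\int_0^tK(x_j-x_i,t-s)\,e_i(s)\cdot u_i(s)ds .$$
The term $i=j$ will be replaced by a matrix. Let
$$\lambda=-2\int_0^\infty e^{iv}\Big(\int G(k)\sin(v|k|)dk\Big)dv,\qquad\hbox{so that}\quad{\rm Im}\,\lambda=-\gamma/2,$$
$$\Lambda_j(t)S=\big(-i\lambda S^-+i\bar\lambda e^{2i\omega_jt}S^+,\ i\lambda e^{-2i\omega_jt}S^--i\bar\lambda S^+,\ -\gamma S^0-2i({\rm Re}\,\lambda)S^3,\ 0\big).$$
We write $\wt A_j(t)=\wt A(x_j,t)$.

\begin{prop}\label{p21}
The vectors $u_j(t)=S_j(t)\Omega$ satisfy
\begin{equation}\label{ueq}
u_j'=(M_j\wt A_j+\Lambda_j)u_j+M_jS_j\,(Ku)_j+\varepsilon_j,
\end{equation}
with $\int_0^T\Vert\varepsilon_j\Vert^2dt\leq Ch\big(1+\int_0^T\Vert(Ku)_j\Vert^2dt\big)$.
\end{prop}

{\it Proof.}\newline
Apply (\ref{heis}) to $\Omega$ and use $S_jA\Omega=S_j\wt A\Omega=\wt Au_j$. It remains to treat
$$M_j(t)S_j(t)\int_0^tK(0,t-s)\,e_j(s)\cdot u_j(s)ds .$$
We have $|K(0,t)|\leq C\delta_h(t)$ and $\Vert u_j'\Vert\leq C(h^{-1/2}+\Vert(Ku)_j\Vert)$. Replacing $u_j(s)$ by $u_j(t)$ therefore gives an error of the stated size. The integral then equals
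$$\lambda e^{-i\omega_jt}u_j^-(t)+\bar\lambda e^{i\omega_jt}u_j^+(t)+O(h+\langle t/h\rangle^{-2}).$$
The multiplication rules of the Pauli matrices turn the main term into $\Lambda_ju_j$.
\hfill$\Box$

Let $V_j(t,s)$ be the propagator of $M_j\wt A_j+\Lambda_j$. It is a $4\times4$ matrix of mirror operators. Define
\begin{equation}\label{Rl}
\begin{split}
R_j^{(0)}(t)&=V_j(t,0)\wt S_j,\\
R_j^{(l)}(t)&=\sum_{l'+l''=l-1}\int_0^tV_j(t,s)M_j(s)(KR^{(l')})_j(s)R_j^{(l'')}(s)ds .
\end{split}
\end{equation}
For an integer $J$, our approximate solution is $R=\sum_{l\leq J}R^{(l)}$. It satisfies
\begin{equation}\label{Req}
R_j'=(M_j\wt A_j+\Lambda_j)R_j+M_j(KR)_jR_j-F_j,
\end{equation}
where $F_j$ is the sum of the $M_j(KR^{(l')})_jR_j^{(l'')}$ with $l',l''\leq J$ and $l'+l''\geq J$.

The operators $S_j$ and $(KR)_j$ commute. Hence $w_j=u_j-R_j\Omega$ satisfies $w_j(0)=0$ and
\begin{equation}\label{weq}
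w_j'=(M_j\wt A_j+\Lambda_j)w_j+M_j(KR)_jw_j+M_jS_j(Kw)_j+F_j\Omega+\varepsilon_j .
\end{equation}

\section{Norm estimate for the retarded interaction.}\label{s3}

Let $m$ be smooth with compact support in $\R^3\setminus\{0\}$. Stationary phase on the sphere, followed by integration by parts in $|\xi|$, shows that
\begin{equation}\label{wave}
E(x,t)=h^2\int m(h\xi)e^{i(x\cdot\xi-t|\xi|)}d\xi\quad\hbox{satisfies}\quad|E(x,t)|\leq\frac{Ch}{h+|x|}\,\delta_h(|t|-|x|).
\end{equation}
The power $3$ in $\delta_h$ may be replaced by any other. The sum of these bounds over the atoms is of order $h^{-1}$. Nevertheless the following holds, without logarithmic loss. Related matrices are studied in \cite{SG}.

\begin{prop}\label{p31}
With probability $1-O(h^{10})$, the operator
$$(u_i)\mapsto\Big(\sum_{i\neq j}\int_0^tE(x_j-x_i,t-s)u_i(s)ds\Big)_j$$
has norm at most $C$ in $L^2([0,T],\ell^2)$.
\end{prop}

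{\it Proof.}\newline
Set $q=\log(1/h)$, and let $\Vert\cdot\Vert_q$ be the $L^q$ norm of a random variable. The maximum of $h^{-C}$ variables has an $L^q$ norm bounded by a constant times the largest of their norms. Enlarge the set of the $x_j$ into a Poisson process $\Pi$ on a large fixed torus, with uniform intensity $\mu$ of total mass $N=Ch^{-2}$. Let $\Pi'$ be an independent copy. The event that one of them has more than $2N$ points is negligible in all that follows.

Let $f$ be the periodization of $\int_0^Te^{i\omega t}E(x,t)dt$. On the cloud, periodizing changes the kernel by $O(h^\infty)$. Let $\mathbf F$ be the matrix $(f(x-y)1_{x\neq y})_{x,y\in\Pi}$. It is enough to prove that $\Vert\,\Vert\mathbf F\Vert\,\Vert_q\leq C$ uniformly in $\omega$. Indeed, the entries are $O(1/(h|\omega|))$ and are Lipschitz in $\omega$. Markov's inequality on a net of $h^{-8}$ frequencies, and Plancherel's theorem, then give the result.

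The Fourier coefficients of $f$ are supported where $|\xi|$ is comparable to $1/h$, and
\begin{equation}\label{adm}
|\widehat f(\xi)|\leq Ch^2\langle|\xi|-\omega\rangle^{-1},\qquad|f(x)|\leq Ch/(h+|x|).
\end{equation}
The same is true of $f_1(x-y)=\int\overline{f(z-x)}f(z-y)d\mu(z)$, which has the form $\int_{-T}^T(T-|t|)e^{i\omega t}E_1\,dt$ with $E_1$ as in (\ref{wave}).

We use three known inequalities for Poisson processes. The first is Bernstein's,
$$\Big\Vert\sum_{x\in\Pi}\phi(x)-\int\phi\,d\mu\Big\Vert_q\leq C(\sqrt q\,\Vert\phi\Vert_{L^2(\mu)}+q\sup|\phi|).$$
The second is the matrix Chernoff bound \cite{Rud}, \cite{Tro}. For vectors $v_x$ in dimension at most $h^{-C}$, it reads
\begin{equation}\label{cher}
\Big\Vert\,\big\Vert\sum_{x\in\Pi}v_xv_x^*\big\Vert\,\Big\Vert_q\leq C\Big(\Big\Vert\int v_xv_x^*d\mu\Big\Vert+q\sup|v_x|^2\Big).
\end{equation}
The third \cite{Wu} says that, if adding a point changes $Z$ by at most $2$, then $Z\geq\E Z+t$ has probability at most $\exp(-\frac t4\log(1+\frac t{2N}))$.

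We also use decoupling. A matrix with zero diagonal is four times the average of its blocks $I\times I^c$ over random subsets $I$. Hence, in $L^q$, its norm is at most four times that of the matrix with the same kernel indexed by $\Pi'\times\Pi$.

{\it Step 1. Most singular values are bounded.} Let $r=\lceil Nq^{-10}\rceil$, and let $s_r$ denote the $r$-th singular value. We show that (\ref{adm}) implies $\Vert s_r(\mathbf F)^2\Vert_q\leq C$.

Take $l=\lceil\sqrt q\rceil$ and expand $\E\,{\rm Tr}(\mathbf F\mathbf F^*)^l$ according to the coincidences among the $2l$ indices. Each partition gives a connected graph without loops, with even degrees and with, say, $v$ vertices. Its value is $N^v$ times a sum of products of Fourier coefficients, over momenta on the edges which obey Kirchhoff's law.

A cactus is a connected graph in which each edge lies on exactly one cycle. The cacti come from the noncrossing partitions, of which there are at most $4^{2l}$. A cycle of length $k\geq2$ gives at most $\sum|\widehat f|^k\leq C^kN^{1-k}$. So each cactus gives at most $NC^l$.

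For any other graph, choose a spanning tree. Some edge of the tree lies on two fundamental cycles, and so its momentum is $\pm\xi\pm\xi'+\zeta$, where $\xi,\xi'$ are free and $\zeta$ does not depend on them. Bound the coefficients of the other tree edges by $Ch^2$, and use $\sum|\widehat f|\leq Cq$. Consider shells of width $1$ and of radii comparable to $1/h$. Two such shells with centers at distance $|z|$ share at most $Ch^{-2}\langle|z|\rangle^{-1}$ lattice points. The sum of $\langle|\xi'+\zeta|\rangle^{-1}$ over one shell is at most $C/h$. The three distinguished edges therefore give at most $Ch^2\cdot hq^3$, and the graph gives at most $Nh(Cq)^{2l+1}$. There are at most $(2l)^{2l}$ partitions, so these graphs are negligible.

Thus $\E\,{\rm Tr}(\mathbf F\mathbf F^*)^l\leq NC_1^{2l}$. The number $Z$ of singular values larger than $2C_1$ has mean at most $N4^{-l}\leq r/2$. Adding a point changes $Z$ by at most $2$. Hence $Z\geq r$ has probability at most $\exp(-cNq^{-20})$, and the claim follows.

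{\it Step 2. The other singular values.} Let $v_x$ be vectors in dimension at most $h^{-C}$ such that
\begin{equation}\label{hyp}
|v_x|\leq1,\qquad\Big\Vert\int v_xv_x^*d\mu\Big\Vert\leq1,\qquad|\langle v_x,v_y\rangle|\leq qh/|x-y| .
\end{equation}
Let $\mathbf T_\Pi$ be the matrix with columns $v_x$, $x\in\Pi$. We show that
\begin{equation}\label{out}
X:=\big\Vert\,\Vert\mathbf T_\Pi\Vert^2\big\Vert_q\leq C\big(1+\Vert s_r(\mathbf T_\Pi)^2\Vert_q\big).
\end{equation}

First let ${\cal U}$ be a set with $\mu({\cal U})\leq qr$, and set $X_{\cal U}=\Vert\,\Vert\mathbf T_{\Pi\cap{\cal U}}\Vert^2\Vert_q$. By decoupling,
$$X_{\cal U}\leq1+4\big\Vert\,\Vert\mathbf T_{\Pi'}^*\mathbf T_{\Pi\cap{\cal U}}\Vert\,\big\Vert_q .$$
Split the kernel $\langle v_x,v_y\rangle$ at $|x-y|=h^{3/4}$. A ball of this radius has mass $O(h^{1/4})$. So the largest number of points in such a ball is bounded in $L^q$, and the near part is bounded by the Schur test.

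For the far part, apply (\ref{cher}) to its rows, conditionally on $\Pi$. By the Schur test again, the first term in (\ref{cher}) is at most $C(1+X_{\cal U})$ in $L^q$. Next,
$$\int_{\cal U}h^2|x-y|^{-2}d\mu(y)\leq C|{\cal U}|^{1/3}\leq Cq^{-3}.$$
By Bernstein's inequality and a net, the largest squared length of a row is at most $Cq^2(q^{-3}+qh^{1/2})\leq C/q$ in $L^q$. Therefore $X_{\cal U}\leq C+CX_{\cal U}^{1/2}$, and $X_{\cal U}\leq C$.

Now let $P$ be the projection on the first $r$ left singular vectors of $\mathbf T_{\Pi'}$. Then
$$\Vert\mathbf T_{\Pi'}^*\mathbf T_\Pi\Vert\leq s_r(\mathbf T_{\Pi'})\Vert\mathbf T_\Pi\Vert+\Vert\mathbf T_{\Pi'}\Vert\,\Vert P\mathbf T_\Pi\Vert .$$
The set ${\cal U}=\{x:|Pv_x|^2>1/q\}$ is independent of $\Pi$, and $\mu({\cal U})\leq qr$. Using the previous bound on ${\cal U}$, and (\ref{cher}) on its complement, we get $\Vert\,\Vert P\mathbf T_\Pi\Vert^2\Vert_q\leq C$. By decoupling, $X\leq1+CX^{1/2}(1+\Vert s_r^2\Vert_q^{1/2})$, which gives (\ref{out}).

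{\it Step 3. Conclusion.} First take $v_x=f(\cdot-x)\in L^2(\mu)$. The Gram kernel is $f_1$, and (\ref{hyp}) holds after division by a constant. Step 1 for $f_1$, together with (\ref{out}), bounds the operator with kernel $f$ from $\ell^2(\Pi)$ to $L^2(\mu)$ in $L^{2q}$. The same argument applies to $\overline{f(-\cdot)}$.

Next condition on $\Pi'$, and take $v_x=(f(z-x))_{z\in\Pi'}$. Then (\ref{hyp}) holds for $v_x/\sigma$, where $\sigma$ depends on $\Pi'$ and $\Vert\sigma^2\Vert_q\leq C$. The second condition is the bound just proved. The first follows from the splitting at $h^{3/4}$. The third follows from Bernstein's inequality and a net. Indeed, the sum $\langle v_x,v_y\rangle$ has mean $f_1(x-y)$, and its terms and its standard deviation are at most $Ch/(h+|x-y|)$.

Here $\mathbf T_\Pi$ is a submatrix of the matrix $\mathbf F$ built on $\Pi\cup\Pi'$. So Step 1 and (\ref{out}) bound it in $L^{2q}$. A last decoupling bounds $\mathbf F$.
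\hfill$\Box$

\section{Expectations of mirror operators.}\label{s4}

\subsection{Diagrams.}

We add to the Poisson process an atom $j$ at $(x,\nu)$, called the root, with $(x,\nu)$ in a compact set. A {\it monomial} is a product, in any order, of entries of $V_j(t,s)$, $R_j^{(l)}(t)$, $(KR^{(l)})_j(t)$ and of their adjoints. The times written here are called {\it external}. We study $\E\langle\Omega,X\Omega\rangle$ for a monomial $X$.

Expand (\ref{Rl}) and the Dyson series of $V$. This produces {\it lines}. A line is a time interval, attached to an atom, which carries a time ordered product of matrices. Each matrix corresponds to one of three {\it events}:
\begin{itemize}
\item a drift $\Lambda_i(t)$;
\item a free field $M_i(t)\wt A_i(t)$;
\item a branching $M_i(t)K(x_i-x_{i'},t-s)\,e_{i'}(s)\cdot$, with $i'\neq i$. It creates a line $[0,s]$ at atom $i'$, which has its top at $s$ and carries $\wt S_{i'}$ at time $0$.
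\end{itemize}
A factor $KR$ begins with a branching without the matrix $M$. All the integrated times are called {\it internal}. The {\it order} is the number of branchings.

Wick's theorem pairs the free fields into the contractions (\ref{contr}). By the Mecke formula \cite{LP}, the sum over distinct atoms other than the root becomes an integral against the product of the intensities. We obtain a sum of {\it diagrams}. The vertices of a diagram are the distinct atoms. Its edges are the contractions and the branchings, the latter being directed towards the new line. The graph is connected. Each half-edge has its own time, and each edge has at least one internal time.

Expand $M$ and $e$ in the exponentials $e^{\pm i\omega t}$. This gives a sign to each half-edge with an internal time. Expand $\Lambda$ likewise, with exponents $0,\pm2$. Give to $S^\pm,S^3,S^0$ the charges $\pm1,0,0$, reversed in adjoint factors. Along a line, each exponent equals the change of charge. The expectation of a product of components of $\wt S_i$ and of their adjoints vanishes unless its total charge is zero. Therefore:
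\begin{equation}\label{neutral}
\hbox{at each atom other than the root, the signs and drift exponents add up to }0.
\end{equation}
In particular all these vertices have even degree, and then so has the root.

\subsection{Reduction to cacti.}

A {\it wave kernel} is a function
$$E(x,y;\tau)=h^2\int m(x,y,h\xi)e^{i((x-y)\cdot\xi-\tau|\xi|)}d\xi .$$
The amplitude $m$ is bounded with all its derivatives, uniformly in $h$, and it is supported in a fixed annulus in its last variable. The bound (\ref{wave}) holds for such kernels. Each edge is a sum of two of them, with $\tau$ equal to plus or minus the difference of its times.

\begin{prop}\label{p41}
Let $E_1,E_2$ be wave kernels and let $w\in C_c^\infty(\R^3)$. For bounded $x,y,\tau_1,\tau_2$,
$$(2\pi)^{-3}h^{-2}\int E_1(x,z;\tau_1)w(z)E_2(z,y;\tau_2)dz$$
is a wave kernel with $\tau=\tau_1+\tau_2$. Its amplitude is
$$m_1(x,z,k)w(z)m_2(z,y,k)+O(h),\qquad z=x-\tau_1k/|k| .$$
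Each seminorm of the amplitude and of the error is controlled by finitely many seminorms of $m_1,w,m_2$.
\end{prop}

{\it Proof.}\newline
The amplitude is exactly
$$(2\pi)^{-3}\iint e^{i(x-z)\cdot\zeta-i\tau_1(|k+h\zeta|-|k|)/h}m_1(x,z,k+h\zeta)w(z)m_2(z,y,k)dz\,d\zeta .$$
The integral in $z$ decays rapidly in $\zeta$. On the support, $(|k+h\zeta|-|k|)/h$ equals $\zeta\cdot k/|k|+O(h|\zeta|^2)$, and its derivatives in $k$ are polynomially bounded in $\zeta$. Taylor's formula and Fourier inversion give the result.
\hfill$\Box$

\begin{prop}\label{p42}
For a given monomial, the series of diagrams converges absolutely, uniformly in $h$, in the external times and in the root. The diagrams which are not cacti contribute $O(h|\log h|^C)$.
\end{prop}

{\it Proof.}\newline
Fix the times and the detunings $\nu_i$. Each vertex has a smooth weight, made of $\rho$ and of the expectation of its $\wt S$ factors. We repeat two operations.

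The first removes a loop and includes it in the weight of its vertex. A loop has the value $h^{-1}\int m(y,y,k)e^{-i\tau|k|/h}dk$, which is $O(\delta_h(\tau))$ together with all its derivatives in $y$. The second removes, by Proposition \ref{p41}, a vertex of degree two other than the root.

A cactus is reduced in this way to the root, with one loop for each cycle. Any other graph is reduced to a connected graph without loops and with even degrees. This graph has $v\geq1$ vertices besides the root, each of degree at least four.

The $\tau$ of each removed loop and of each remaining edge is a signed sum of times. These sets of times are disjoint, and each contains an internal time. Integrating one such time for each $\tau$, and using (\ref{wave}), we are left with
\begin{equation}\label{core}
h^{-2v}\int\prod_{\{y,y'\}\ {\rm edge}}\frac h{h+|y-y'|}\,dy_1\dots dy_v
\end{equation}
over a bounded set.

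Fix a minimal spanning tree of the $v+1$ points and the dyadic sizes of its lengths, all lengths below $h$ being counted as $h$. There are $O(|\log h|^v)$ choices. For $h\leq r\leq1$, the tree edges of size at most $r$ divide the points into $c(r)$ clusters. Let $e(r)$ be the number of edges of the graph which join different clusters. Up to a constant for each edge, this sector contributes at most
$$\exp\int_h^1\big[2v-3(v+1-c(r))-e(r)\big]\frac{dr}r .$$
If $c=1$, the bracket is $-v\leq-1$. Otherwise, among the clusters not containing the root, let $c_1$ be the number of single points and $c_2$ the number of the others. Every cut of the graph has at least two edges. Hence
$$c=1+c_1+c_2,\qquad v\geq c_1+2c_2,\qquad e\geq2c_1+c_2+1,$$
and the bracket is again at most $-1$. Thus (\ref{core}) is $O(h|\log h|^v)$.

The number of lines is bounded for a given monomial. Label the $l$ contractions and the $l'$ drifts, and let their times vary freely on their lines; this brings a factor $1/(l!\,l'!)$. There are $C^{l+l'}$ choices of lines and signs, and each is bounded as above with a constant $C^{l+l'}$. The sum over $l,l'$ converges.
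\hfill$\Box$

\subsection{The limit of a cactus.}

The {\it base} of a cycle is its vertex nearest to the root. A loop is called a {\it short} cycle. It is a contraction within one atom. A {\it long} cycle has $r\geq1$ other atoms. Going around it, we meet half-edges with the times
$$t\ ({\rm base}),\quad(s_1,s_1'),\ \dots,\ (s_r,s_r'),\quad t'\ ({\rm base}).$$
We start from the base half-edge which stands on the left in the operator product.

\begin{prop}\label{p43}
Up to an error which tends to $0$ with $h$, uniformly in the external times and in the root, the expectation of a monomial is the sum of the cacti described below. If there are factors $KR$, each term is multiplied by a number of modulus one depending on their times.

i) Only the nonoscillating part of $\Lambda$ occurs.

ii) A short cycle has two half-edges at the same time, of signs $\eta$ on the left and $-\eta$ on the right. Its weight is $\gamma n_\eta$ if they lie on different lines. If they lie on the same line, its weight is a constant of real part $\gamma n_\eta/2$. Here $n_\eta$ is taken at $|k|=1$.

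iii) In a long cycle, the half-edges $t,s_i'$ have a sign $\eta$ and the half-edges $s_i,t'$ have the sign $-\eta$ (external half-edges excepted). The cycle consists of two directed paths from the base, one of which may be empty. They are either joined by a contraction (type I), or they end at the same atom (type II). At a base located at $y$, its weight is
\begin{equation}\label{cycle}
2\pi\int_{S^2}d\theta\prod_em_e(\theta)\int\delta\Big(t-t'-\sum_i(s_i-s_i')\Big)\prod_{i=1}^rw_i(s_i,s_i';y-L_i\theta)\,ds\,ds' ,
\end{equation}
where the time orderings of the diagram are imposed, and
$$L_i=t-s_i-\sum_{i'<i}(s_{i'}-s_{i'}'),\qquad w_i(s,s';y)=W\int\rho(y,\nu)e^{-i\eta W\nu(s-s')}Y_i(s,s';y,\nu)d\nu .$$
The factor $m_e$ is $-i\eta G$ for a branching followed along its direction, $i\eta G$ for a branching followed against it, and $Gn_\eta$ for a contraction. The function $Y_i$ is the value of the lines of atom $i$ and of all the cycles based there. The base keeps the phases $e^{i\eta W\nu t}$ and $e^{-i\eta W\nu t'}$ of its internal half-edges, $\nu$ being its own detuning.
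\end{prop}

In particular, the root carries only the lines of the monomial. Every other atom carries one line, or two if it is the common end of the paths in a cycle of type II.

{\it Proof.}\newline
By Proposition \ref{p42}, it is enough to consider one cactus, with a fixed order of the events on each line. By Proposition \ref{p41}, each cycle $c$ gives
$$h^{-1}\int m_c(k)e^{-i\tau_c|k|/h}dk,$$
and $m_c$ may be replaced by its leading term. For each cycle, replace one internal time by the variable $\tau_c/h$. The remaining times run over a convex polyhedron. The integrand is smooth, apart from a factor $e^{i\Phi/h}$, where $\Phi$ is the sum of the times weighted by their signs and drift exponents. If $\Phi$ depends on the remaining times, one integration by parts shows that the diagram tends to zero.

So we may assume that the drift exponents vanish, and that on each cycle the signs of the internal times are their coefficients in $\tau_c$, up to a common sign. Start from the atoms at which no long cycle is based, and go towards the root. By (\ref{neutral}), the half-edges $s_i$ and $s_i'$ have opposite signs. It follows that all the edges of a cycle, followed in the same direction, have the same $\eta$ in (\ref{contr}) and (\ref{K}). Thus
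$$\tau_c=\eta\Big(t-t'-\sum_i(s_i-s_i')\Big),$$
and the internal half-edges at the base have opposite signs.

Suppose that a long cycle is a directed cycle of branchings. Then $\pm\tau_c$ is a sum of at least two independent nonnegative time differences. The factor $\delta_h(\tau_c)$ makes the diagram tend to zero. In any other cycle, a branching is reached from the root by a directed trail which enters the cycle through its base. So all the edges of the cycle which precede it are branchings with the same direction. Since every atom is reached by a branching, the cycle is of type I or II.

When the $\tau_c$ vanish, the only time inequality which becomes an identity is the one between the two ends of a short cycle lying on one line. The other faces of the polyhedron move by $O(\sum|\tau_c|)$. Hence $\tau_c/h$ is integrated over a half-line in that case, and over $\R$ in all the others. We conclude with
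$$\int_\R e^{iv}\int m(k)e^{-iv|k|}dk\,dv=2\pi\int_{S^2}m(\theta)d\theta .$$
The same integral with $e^{-iv}$ in place of $e^{iv}$ is zero. For real $m$, integration over a half-line gives half of these values for the real parts. The points $y-L_i\theta$ are given by Proposition \ref{p41}, with $\theta=\eta k/|k|$ after orienting the edges.
\hfill$\Box$

\subsection{Summation of the cacti.}

From now on, at the atoms other than the root, we sum over the drifts and the short cycles before taking absolute values. This does not affect the order.

\begin{prop}\label{p44}
If (\ref{small}) holds with $c_0$ small enough, there are even functions $\alpha,c\in L^1(\R)\cap L^\infty(\R)$, independent of $W$, with the following property. Weight each term by $2^{\rm order}$. Then the sum of the absolute values of the $w_i(s,s';y)$ is at most $W\alpha(W(s-s'))$, and the sum of the absolute values of the cycles (\ref{cycle}) is at most $Wc(W(t-t'))$.
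\end{prop}

{\it Proof.}\newline
In this proof the constants depend only on $g$ and $\beta$.

{\it Step 1. Damping.} Between two half-edges of long cycles, the drifts and the short cycles add up to a matrix semigroup. It acts on $\C^4$ if one line is present and on $\C^4\otimes\C^4$ if two are. Set $\Gamma=\gamma(1+2n^0)$. For one line, Proposition \ref{p43} gives a generator with the diagonal entries of real parts $-\Gamma/2,-\Gamma/2,-\Gamma,0$. Its only other entry couples $S^3$ to $S^0$. For two lines, the generator is the sum of the two one-line generators and of
$$\gamma\sum_\eta n_\eta M_\eta\otimes M_{-\eta},$$
with conjugate matrices on an adjoint line.

This generator is block triangular with respect to the number of indices equal to $0$. Consider the block where neither index is $0$. Divide $S^3$ by $\sqrt2$, and conjugate by the diagonal matrix whose entries are suitable powers of $n_+/n_-$. All the nonzero off-diagonal entries then have the modulus
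$$2\gamma\sqrt{n_+n_-}=2\gamma\sqrt{n^0(1+n^0)}<\Gamma .$$
The row $(3,3)$ has two such entries and a diagonal entry of real part $-2\Gamma$. Every other row has at most one, and a diagonal entry of real part at most $-\Gamma$. By Gershgorin's theorem, the spectrum of this block lies in the open left half-plane. So the semigroups are bounded. They are $O(e^{-\kappa t})$, for some $\kappa>0$, on the indices which are not all $0$.

The rows of index $0$ of $M_\pm$ and $\Lambda$ vanish. Therefore the index of a line is not $0$ between its top and any half-edge of a long cycle which it carries. Suppose that $l$ long cycles are based at the atom. Let $L$ be the largest distance from one of their base times to the top of its line. The product of the matrices at this atom is then at most $C^{l+1}e^{-\kappa L}$.

{\it Step 2. One atom.} Assume that the cycles based at the atom obey the bound with a function $c$. Let $(t_1,t_1'),\dots,(t_l,t_l')$ be their base times. The detuning $\nu$ occurs only in the phases and in the expectation of at most two $\wt S$ factors. This expectation is a linear combination of the four functions $f$ in (\ref{a0}). So the integral in $\nu$ is at most
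$$CW\alpha_0\Big(W(s-s')+\sum_{k\leq l}\pm W(t_k-t_k')\Big).$$
Write $e^{-\kappa L}=\kappa\int_L^\infty e^{-\kappa L'}dL'$. For given $L'$ and given differences $t_k-t_k'$, each $t_k$ runs over an interval of length at most $L'$. The cycles are unordered, and $\int_0^\infty\kappa e^{-\kappa L'}L'^l\,dL'/l!=\kappa^{-l}$. The bound on $w_i$ therefore holds with
\begin{equation}\label{al}
\alpha=C_1\sum_{l\geq0}C_1^l\,\alpha_0*c^{*l}.
\end{equation}

{\it Step 3. One cycle.} In (\ref{cycle}), use the variables $s_i$ and $v_i=W(s_i-s_i')$. For given $\theta$ and given $v_1,\dots,v_r$, each $s_i$ lies in a set of length at most $\min(T,d_\rho)$, because $y-L_i\theta$ belongs to the cloud. There are $2r+1$ shapes of cycle, with at most $r+1$ branchings. So the bound on the cycles holds with
\begin{equation}\label{cc}
c=\sum_{r\geq1}\big(C_1\min(T,d_\rho)\,\alpha\big)^{*r}.
\end{equation}
Iterate (\ref{al}) and (\ref{cc}) from $c=0$, which amounts to an induction on the depth of the cactus. If $C_1\geq1$ and $c_0\leq1/(8C_1^3)$, the iterates increase and satisfy
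$$\Vert c\Vert_1\leq1/(2C_1),\qquad\Vert\alpha\Vert_1\leq2C_1\Vert\rho\Vert_* .$$
They are also uniformly bounded, since $\alpha_0$ is bounded. Their limits have the required properties.
\hfill$\Box$

We assume (\ref{small}) from now on.

\begin{prop}\label{p45}
i) For a product of a given number of factors $V,R,KR$ and their adjoints, the sum of the absolute values of the limit diagrams, weighted by $2^{\rm order}$, is bounded independently of $J$.

ii) Suppose that the product has at most two factors $R$ and $2\ell$ factors $V$, the latter with their times in one interval of length $1/\ell$. Suppose that it has $2l\leq2\ell$ factors $KR$. Then the bound is $C^\ell\ell^l$, with $C$ independent of $\ell$ and $J$.
\end{prop}

{\it Proof.}\newline
Let $N(s)$ be the number of lines of the root containing the time $s$. The drifts at the root give at most $\exp(C\int N)$. The cycles with two internal base times give at most $\exp(C\int N^2)$, since
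$$\iint N(t)N(t')Wc(W(t-t'))dt\,dt'\leq\Vert c\Vert_1\int N^2 .$$
A cycle with one external base time gives at most $CW\Vert c\Vert_\infty\int N$, and a cycle with two gives at most $CW\Vert c\Vert_\infty$. This proves i). In case ii), we have $\int N\leq C$ and $\int N^2\leq C\ell$. The number of partial pairings of the $2l$ external half-edges is at most $(C\ell)^l$.
\hfill$\Box$

\section{Comparison with the true dynamics.}\label{s5}

Let ${\cal G}$ be the event on which there are at most $Ch^{-2}$ atoms, and Proposition \ref{p31} holds for the kernels (\ref{K}) and for the amplitude $\varphi^2G^2$. Its complement has probability $O(h^{10})$. For a family of vectors, set
$$\av y^2=h^2\,\E\Big(1_{\cal G}\sum_j\Vert y_j\Vert^2\Big).$$
By the Mecke formula, Section \ref{s4} applies to such sums.

\begin{theo}\label{t51}
One has $\displaystyle\lim_{J\to\infty}\limsup_{h\to0}\sup_{t\leq T}\av{w(t)}=0$.
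\end{theo}

{\it Proof.}\newline
Let ${\cal E}(t)=\limsup_{J}\limsup_{h}\sup_{s\leq t}\av{w(s)}^2$. It is finite by Proposition \ref{p45}, and ${\cal E}(0)=0$. Set
$$f_j=M_jS_j(Kw)_j+F_j\Omega+\varepsilon_j .$$
The matrices $M_j$ and the operators $S_j$ are bounded. The terms of $F_j$ have order larger than $J$. So Propositions \ref{p21}, \ref{p31} and \ref{p45} give
\begin{equation}\label{fb}
\limsup_J\limsup_h\int_0^t\av{f(s)}^2ds\leq C{\cal E}(t).
\end{equation}

{\it Step 1. A short interval.} Let $\ell\geq1$ be an integer, and let $t_0\leq t\leq t_0+1/\ell$. We omit the index $j$. Duhamel's formula for (\ref{weq}) reads $w(t)=Zy$, where $y=(w(t_0),\ell^{-1/2}f,w)$ and
$$Z(y_0,y_1,y_2)=V(t,t_0)y_0+\int_{t_0}^tV(t,s)\big(\ell^{1/2}y_1(s)+M(s)(KR)(s)y_2(s)\big)ds .$$
The operator $Q=ZZ^*$ is a nonnegative matrix of mirror operators on ${\cal D}$:
$$Q=V(t,t_0)V(t,t_0)^*+\ell\int_{t_0}^tVV^*ds+\int_{t_0}^tVM(KR)(KR)^*M^*V^*ds .$$
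Set $\mu_k=h^2\E\big(1_{\cal G}\sum_j\langle w_j(t),Q_j^kw_j(t)\rangle\big)$. By the Cauchy--Schwarz inequality, $\mu_0^2\leq\mu_1\av y^2$, and the sequence $\mu_k$ is logarithmically convex. Hence
\begin{equation}\label{logc}
\mu_0^{1+1/\ell}\leq\mu_\ell^{1/\ell}\Big(\av{w(t_0)}^2+\frac1\ell\int_{t_0}^t\av f^2ds+\int_{t_0}^t\av w^2ds\Big).
\end{equation}

We now bound $\mu_\ell$. The components of $S(t)$ are contractions which commute with the entries of $Q$. Therefore
$$\langle w,Q^\ell w\rangle\leq8\sum_a\langle\Omega,(Q^\ell)_{aa}\Omega\rangle+2\langle R\Omega,Q^\ell R\Omega\rangle .$$
The right hand side contains only mirror operators. It is nonnegative, so $1_{\cal G}$ may be dropped. Expand $Q^\ell$. A term in which the third part of $Q$ occurs $l$ times is an integral over the external times, against a measure of mass at most $\ell^{-l}$. By Proposition \ref{p45} ii), $\limsup_h\mu_\ell\leq C^\ell$, uniformly in $J$, $t_0$ and $t$.

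From (\ref{fb}) and (\ref{logc}) we get
$${\cal E}(t)^{1+1/\ell}\leq C\big({\cal E}(t_0)+\ell^{-1}{\cal E}(t)\big),$$
with $C$ independent of $\ell$. If ${\cal E}(t)\geq e^{-\ell}$, then ${\cal E}(t)^{1/\ell}\geq1/e$. So there is $C_2>1$ such that, for all large $\ell$,
$${\cal E}(t)\leq\max\big(e^{-\ell},C_2{\cal E}(t_0)\big).$$

{\it Step 2. Iteration.} Suppose that ${\cal E}(t_0)=0$, and set $\tau=1/(2\log C_2)$. After $\lceil\tau\ell\rceil$ steps we obtain ${\cal E}(t)\leq C_2e^{-\ell/2}$ for $t\leq\min(t_0+\tau,T)$. Let $\ell\to\infty$. Then ${\cal E}$ vanishes up to that time. Since $\tau$ does not depend on $t_0$, it vanishes on $[0,T]$.
\hfill$\Box$

\section{The kinetic limit.}\label{s6}

\subsection{The limit $h\to0$.}

We prove Theorem \ref{main} i). The sign $\approx$ means that the difference tends to zero when $h\to0$ and then $J\to\infty$. The event ${\cal G}^c$ is negligible throughout. For the true observables, this follows from their polynomial bounds in $1/h$ and in the number of atoms. For mirror operators, it follows from Proposition \ref{p42} and the Cauchy--Schwarz inequality.

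{\it The atoms.} Let $z_W(t,x,\nu)$ be the sum of the limit diagrams, of all orders, of $\langle\Omega,R^3_j(t)\Omega\rangle$. The series converges uniformly, so $z_W$ is continuous. Set $p_W=(1+z_W)/2$.

By Theorem \ref{t51}, we may replace $\sigma_j^3(t)\Omega$ by $R_j^3(t)\Omega$ in $P_h(t)\Omega$. The mean of the squared norm is then a sum of diagrams with two roots. Those which are not connected give the square of the modulus of the mean. In a connected one, the second root can be treated as an ordinary vertex of even degree. Proposition \ref{p42} then applies, and a factor $h^2$ is left over. The case of equal roots is also $O(h^2)$. This proves the first statement. It also shows that $z_W$ is real, with $|z_W|\leq1$, wherever $\rho>0$.

We shall need one more identity. After averaging against a test function of $(x_j,\nu_j)$, Theorem \ref{t51} and the bound on $\av{R^*\Omega}$ give
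$$\langle\Omega,R^{-\eta}R^\eta\Omega\rangle\approx\langle\Omega,R^{-\eta}S^\eta\Omega\rangle=\langle\Omega,S^\eta R^{-\eta}\Omega\rangle\approx\langle\Omega,S^\eta S^{-\eta}\Omega\rangle .$$
Since $S^\eta S^{-\eta}=(1+\eta S^3)/2$, it follows that, wherever $\rho>0$,
\begin{equation}\label{pauli}
\hbox{the limit diagrams of }\langle\Omega,R^{-\eta}(t)R^\eta(t)\Omega\rangle\hbox{ add up to }(1+\eta z_W(t))/2 .
\end{equation}

{\it The photons.} In the expressions of $D$ and $D^*$ given by (\ref{heis}), replace $A^\varphi$ by its mirror and $S_i$ by $R_i$. Call the results $\wt D$ and $\wt D^\sharp$. The vector $(D-\wt D)\Omega$ is a field radiated by the $w_i$.

By Plancherel's theorem in $x$, the squared norm in $L^2(dx)$ of this field is bounded by quadratic forms in $w$. Their kernels are $Ch^2E(x_j-x_i,s-s')$ and its conjugate, where $E$ has the amplitude $\varphi^2G^2$. Proposition \ref{p31}, its adjoint, and (\ref{wave}) for $i=j$ therefore give
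$$\E\Big(1_{\cal G}\int\Vert(D-\wt D)\Omega\Vert^2dx\Big)\leq C\int_0^T\av w^2ds .$$
The same holds for $D^*-\wt D^\sharp$.

Section \ref{s4} applies to products of $\wt D$, $\wt D^\sharp$ and their adjoints. The root is now the point $x$, with no atom. Its half-edges have internal times and zero detuning, and each brings a factor $\varphi$. In particular $\wt D\Omega$ and $\wt D^*\Omega$ are bounded in mean square. So, in $L^1$ of $X$ and of the probability space,
$$I_h\approx\langle\Omega,D^*\wt D\Omega\rangle=\langle\Omega,\wt DD^*\Omega\rangle\approx\langle\Omega,\wt D\wt D^\sharp\Omega\rangle .$$
Let $I_W(t,x)$ be the sum of the limit diagrams of the last expression.

To compute its variance, take two copies of the quantum system with the same points. There is no contraction between the copies, and each copy has even degrees. So the graph of each copy is connected, contains the root, and is a union of cycles. In a cactus, two such graphs without common edge meet only at the root. Hence the variance tends to zero, and Theorem \ref{main} i) is proved.
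\hfill$\Box$

\subsection{The limit $W\to\infty$.}\label{s6.2}

We prove Theorem \ref{main} ii). All constants are now independent of $W$, and no adjoint factor occurs. Let $C_\eta(x;t,t')$ be the sum of all the long cycles (\ref{cycle}) of sign $\eta$ based at $x$.

{\it Step 1. Short time intervals.} At a given atom, consider the diagrams which have a drift, or a half-edge of a cycle based there, in a time interval $I$. By the proof of Proposition \ref{p45}, their sum is $O(|I|)$, since only $\Vert c\Vert_1$ enters. In particular $z_W$ is Lipschitz in $t$, uniformly in $W$.

Now look at an atom of a long cycle, with half-edges $s,s'$. Up to $O(|s-s'|)$, we may discard all the other events between these two times. On the first path, the top of the line is $s$, with the component $S^{-\eta}$, and the matrix $M_\eta$ stands at $s'<s$. As $(M_\eta S)^{-\eta}=i\eta S^3$, we get $Y=i\eta z_W1_{s>s'}$. On the second path we get in the same way $Y=-i\eta z_W1_{s<s'}$. At the common end of the two paths, we use (\ref{pauli}).

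Multiply each $Y$ by the factors $m_e$ of the branchings which arrive at its atom. Up to $O(|s-s'|)$, the three results are
\begin{equation}\label{three}
Gz_W1_{s>s'},\qquad Gz_W1_{s<s'},\qquad G^2(1+\eta z_W)/2 .
\end{equation}

{\it Step 2. Transport.} In (\ref{cycle}), use the variables $L_i$ and $v_i=W(s_i-s_i')$. Along each of the two paths, the time ordering says that the $L_i$ are positive and increasing. Also $s_i=t-L_i+O(\sum|v_k|/W)$.

Insert (\ref{three}), with $z_W$ taken at the time $t-L_i$, and replace the conditions $s_i,s_i'\geq0$ by $L_i\leq t$. In each factor $w_i/W$ the error is $O(\sum|v_k|/W)$. Both that factor and its replacement are bounded by $\alpha(v_i)$, by Step 2 of the proof of Proposition \ref{p44}. The series (\ref{cc}) converges in $L^1$. Dominated convergence therefore gives, uniformly in $t$ and $x$,
\begin{equation}\label{conv}
\int_{0\leq t-v/W\leq T}\big|W^{-1}C_\eta(x;t,t-v/W)-c_\eta(t,x;v)\big|dv\to0 .
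\end{equation}
Here $c_\eta$ is the series of convolutions in $v$ obtained after the replacements. It satisfies $|c_\eta|\leq Cc$.

Let $\widehat c_\eta(t,x;\nu)=\int c_\eta e^{i\eta\nu v}dv$. The convolutions become products. The transforms of the first two factors in (\ref{three}), after integration against $\rho$, add up to $b\rho z_W$. The transform of the third is $Gb\rho(1+\eta z_W)/2$. The ordered integrals along the two paths give two exponentials. Up to the distance $L$, their product is $e^{\Theta(L)}$, with
$$\Theta(L)=b(\theta)\int_0^L(\rho z_W)(t-L',x-L'\theta,\nu)dL' .$$
Adding the cycles of type I and of type II, we find
$$\widehat c_\eta=\int_{S^2}b(\theta)\Big[n_\eta(e^{\Theta(t)}-1)+\int_0^tb(\theta)\Big(\rho\,\frac{1+\eta z_W}2\Big)(t-L,x-L\theta,\nu)e^{\Theta(L)}dL\Big]d\theta,$$
where $n_+=n^0$ and $n_-=1+n^0$. The bracket is the same for both signs, because $\int_0^t\Theta'e^\Theta dL=e^{\Theta(t)}-1$. Thus
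\begin{equation}\label{chat}
\widehat c_\eta(t,x;\nu)=\int_{S^2}b(\theta)\big(n_W(t,x,\theta,\nu)-n^0\big)d\theta,
\end{equation}
where
\begin{equation}\label{nW}
n_W=n^0e^{\Theta(t)}+\int_0^tb(\theta)(\rho p_W)(t-L,x-L\theta,\nu)e^{\Theta(L)}dL .
\end{equation}
This is the solution of the first equation in (\ref{EM}), with $p$ replaced by $p_W$.

{\it Step 3. The rate equation.} Sort the diagrams of $z_W(t)$ according to their latest event at the root, at a time $s$. We use $(M_\eta M_{-\eta}S)^3=-2S^3$. A drift contributes $-\gamma-2i({\rm Re}\,\lambda)z_W(s)$. A short cycle contributes $z_W(s)$ times a constant of real part $-\gamma(1+2n^0)$. By Step 1, the long cycles contribute
$$\sum_\eta\int_0^sC_\eta(x;s,s')e^{i\eta W\nu(s-s')}\big(-2z_W(s)+O(s-s')\big)ds' .$$
The remainder tends to zero, because $|C_\eta|\leq Wc(W(s-s'))$ and $c\in L^1$. Since $\widehat c_\eta$ is real,
$${\rm Re}\int_0^\infty c_\eta e^{i\eta\nu v}dv=\widehat c_\eta/2 .$$
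Take real parts, and use (\ref{conv}) and (\ref{chat}). Uniformly on $[0,T]\times\{\rho>0\}$,
$$z_W(t)=z_W(0)-\int_0^t\Big(\gamma+z_W\int_{S^2}b(\theta)(1+2n_W)d\theta\Big)ds+o(1).$$
With $z_W=2p_W-1$, this is the integrated form of the second equation in (\ref{EM}), up to $o(1)$. By (\ref{nW}), $n_W$ is a bounded and Lipschitz function of the past of $p_W$, for the supremum norm on $\{\rho>0\}$. Gronwall's lemma gives $p_W\to p$ and $n_W\to n$ uniformly.

{\it Step 4. The intensity.} The diagrams of $\langle\Omega,\wt D\wt D^\sharp\Omega\rangle$ have a single cycle at the root, of sign $\eta=+$, with the extra factor $\varphi(\theta)^2$. The short cycle gives
$$\int_{S^2}G\varphi^2n^0d\theta\int_\R|\widehat\chi|^2d\nu .$$
The long cycles give
$$W\iint\chi(W(t-s))\overline{\chi(W(t-s'))}\,C_+^\varphi(x;s,s')ds\,ds',$$
where $C_+^\varphi$ is $C_+$ with the factor $\varphi^2$ inserted in the integral over $S^2$. Step 2 applies to $C_+^\varphi$. Since $n_W$ is uniformly Lipschitz in $t$, this double integral equals
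$$\int_{S^2\times\R}G\varphi^2|\widehat\chi|^2(n_W-n^0)d\theta\,d\nu+o(1).$$
Adding the two terms and using $n_W\to n$ completes the proof of Theorem \ref{main}.
\hfill$\Box$

\end{document}
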